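\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{BN}{Brill-Noether Theorem}
\newtheorem*{HBN}{Brill-Noether Theorem for Fixed Gonality}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\mult}{\operatorname{mult}}
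\newcommand{\init}{\operatorname{in}}
\newcommand{\lead}{\operatorname{top}}
\newcommand{\red}{\operatorname{red}}

\begin{document}

\title[A uniform Brill-Noether theorem for vector bundles]{Tropical zero estimates and a uniform Brill-Noether theorem for vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the dimensions of the twisted Brill-Noether loci of every semistable vector bundle on a general curve of any genus and gonality. Their codimension is at least that predicted by the theory of line bundles, up to a factor depending only on the rank. The same bound follows for all components of all Brill-Noether loci in moduli spaces of stable bundles. The proof shows that theta functions of vector bundles degenerate to tensors of bounded width, and counts the zeros of such tensors tropically.
\end{abstract}

\maketitle

\section{Introduction}

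Let $X$ be a smooth projective curve of genus $g\ge 2$ over an algebraically closed field $F$. For a vector bundle $E$ on $X$, put
\[
W^a(E)=\{\xi\in\Jac(X) : h^0(E\otimes\xi)\ge a\}.
\]
We write $\chi(E)=a-b$. By Serre duality there is no loss in assuming $1\le a\le b$. When $E$ is a line bundle these are the classical loci of special divisors, and two theorems give their dimensions.

\begin{BN}\cite{GH}
If $X$ is general and $E$ is a line bundle, then $W^a(E)$ has codimension $ab$. It is empty if $ab>g$.
\end{BN}

\begin{HBN}\cite{Pfl,JR}
If $X$ is a general cover of $\PP^1$ of degree $k$ in characteristic zero and $E$ is a line bundle, then $W^a(E)$ has codimension $\min_{0\le\ell<a}\{(a-\ell)(b-\ell)+\ell k\}$. It is empty if this number exceeds $g$.
\end{HBN}

\noindent We allow $k=\infty$, meaning that $X$ is general in moduli. In both theorems the codimension is at most
\[
\beta_k(a,b)=b+a\min\{b,k\}.
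\]

The analogous questions in rank $n\ge2$ are largely open; see \cite{New}. The naive statements are false. On a general curve, rank two bundles with canonical determinant give nonempty loci of negative expected dimension \cite{Muk,BeF}, and there are semistable bundles with $\chi(E)=0$ and $W^1(E)=\Jac(X)$ \cite{Ray}. Teixidor i Bigas constructed components of the expected dimension \cite{Tei91} and proved a Petri theorem for $W^a(E)$ when $E$ is \emph{general} \cite{Tei14}. Results that apply to \emph{all} semistable bundles have had the strength of Clifford's theorem rather than that of the Brill-Noether theorem. The strongest come from K3 surfaces \cite{BaF,FL}, and in slope $g-1$ they allow about $ng/4$ sections.

We show that both theorems above hold for every semistable bundle, up to a factor that depends neither on the genus nor on the gonality.

\begin{theorem}\label{Thm:Main}
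For each $n$ there is a constant $c_n$ with the following property. Let $X$ be a general curve of genus $g$ in any characteristic, with $k=\infty$, or a general genus $g$ cover of $\PP^1$ of degree $k$ in characteristic zero or greater than $k$. Let $E$ be any semistable bundle of rank $n$ on $X$, with $\chi(E)=a-b$ and $c_n\le a\le b$. Then every component of $W^a(E)$ has codimension at least $\beta_k(a,b)/c_n$.
\end{theorem}

\noindent Direct sums of copies of a line bundle show that the order of magnitude is correct. Raynaud's examples show that some lower bound on $a$ is needed. That restriction disappears when $E$ is allowed to vary.

\begin{corollary}\label{Cor:Moduli}
Let $X$ be as in Theorem~\ref{Thm:Main}, let $1\le a\le b$, and put $c'_n=2c_n^2$.
\begin{enumerate}
\item In the moduli space of stable bundles of rank $n$ and Euler characteristic $a-b$, every component of the locus where $h^0\ge a$ has codimension at least $\beta_k(a,b)/c'_n$.
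\item If some semistable bundle of rank $n$ has $h^0=a$ and $h^1=b$, then $\beta_k(a,b)\le c'_ng$.
\end{enumerate}
\end{corollary}

\noindent On a general curve, every component of every higher rank Brill-Noether locus therefore has codimension between $ab/c'_n$ and the expected value $ab$.

\begin{remark}
The constants are effective, but doubly exponential in $n^2$. We do not determine the exact dimensions of these loci, and we prove no higher rank analogue of the Gieseker-Petri theorem.
\end{remark}

Our starting point is the approach of Jensen and Payne \cite{JP}, following \cite{CDPR}, in which a curve is degenerated to a chain of loops and a linear series is examined one loop at a time. We degenerate first to elliptic curves and then to loops, with the torsion conditions used for fixed gonality in \cite{Pfl,Lar}. The objects that we follow through the degeneration are sections of bundles on the Jacobian.

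For a line bundle, the theta function degenerates to a product with one factor for each elliptic curve. In higher rank the theta function may vanish identically, and its limit need not factor. We replace it by a vector of Pl\"ucker coordinates and prove that the limit has bounded \emph{width}: across each node, it is a sum of boundedly many products. The key step, Lemma~\ref{Lem:Narrow}, is a discrete version of the argument of Uhlenbeck and Segal that bounds the uniton number of a harmonic map \cite{Uhl,Seg}. The notion of width is the one used in algebraic complexity theory \cite{Nis}.

The second ingredient is a \emph{zero estimate}. A tensor of bounded width on a product of $m$ Tate curves has $O(m)$ zeros, counted with multiplicity, along a sequence of points that moves monotonically around every loop. Finally, we pass from counting sections to bounding dimensions by intersecting many translates of $W^a(E)$.

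\section{Background}

\subsection{Reduction and width}

Let $K$ be a valued field with valuation ring $R$. The \emph{reduction} of a subspace $U\subset K^s$ is the image of $U\cap R^s$ over the residue field. Reduction preserves dimensions and inclusions, and commutes with exterior powers.

Suppose $R$ is discrete, and consider a vector bundle on a smooth proper $R$-scheme with connected geometric fibers. A nonzero section over the generic fiber has a scalar multiple that extends, with nonzero restriction to the special fiber. We call this restriction its reduction. The multiplicity of a section at a point is the least multiplicity of its local coordinates. It can only increase when the section and the point are both reduced.

\begin{definition}
A tensor $f\in H_1\otimes\cdots\otimes H_m$ has \emph{width} at most $\rho$ if, for each $i$, it has rank at most $\rho$ in $(H_1\otimes\cdots\otimes H_i)\otimes(H_{i+1}\otimes\cdots\otimes H_m)$.
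\end{definition}

\noindent This condition is the vanishing of certain minors. It is preserved by reduction and by linear maps on the factors.

\subsection{Vector bundles and Jacobians}\label{Sec:Facts}

We use the following standard results.

\begin{enumerate}
\item In a flat projective family of geometrically integral curves over a complete discrete valuation ring, a semistable bundle on the generic fiber extends, after a finite base change, to a flat family whose special fiber is torsion free and semistable. This is Langton's theorem \cite{Langton}; see \cite{Langer} for this generality.
\item A semistable bundle of rank $n$ with $h^0$ and $h^1$ both nonzero has $h^0,h^1\le ng$, by Clifford's theorem \cite[Theorem~2.1]{BGN}.
\item Two irreducible closed subvarieties of a simple abelian variety of dimension $g$ over an algebraically closed field meet if their dimensions add up to at least $g$. This is due to Barth over $\mathbb{C}$, and to Debarre and Moonen in general \cite{DM}.
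\item The geometric generic curve of genus $g$ has simple Jacobian, and so does the generic hyperelliptic curve in characteristic different from $2$ \cite{Koi,Mor}. In characteristic zero or greater than $k$, the closure in $M_g$ of the locus of degree $k$ covers of $\PP^1$ is irreducible \cite{Ful}. It contains the hyperelliptic locus, so its generic Jacobian is simple too.
\end{enumerate}

\section{A tropical zero estimate}\label{Sec:Zeros}

Fix positive integers $M$ and $d$, and let $I=\{0,\ldots,M-1\}$. Put $F_g=F$, and let $F_{i-1}$ be the completed algebraic closure of $F_i(\!(q_i)\!)$. It is a valued field with residue field $F_i$. Let $Y_i$ be the Tate curve over $F_{i-1}$ with parameter $q_i^M$, and let $\sigma_i\in Y_i$ be the class of $q_i$. The points $j\sigma_i$, for $j\in I$, are evenly spaced around the skeleton of $Y_i$.

Let $H_i$ be the space of analytic functions on the multiplicative group with $\theta(q_i^Mu)=u^{-d}\theta(u)$. It is the space of sections of a line bundle of degree $d$ on $Y_i$. We omit extensions of scalars from the notation.

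\begin{proposition}\label{Prop:Zeros}
Let $f\in H_1\otimes\cdots\otimes H_m$ be a nonzero tensor over $F_0$ of width at most $\rho$. Then
\[
\sum_{j\in I}\mult_{(j\sigma_1,\ldots,j\sigma_m)}f\le c(d,\rho)\,m,
\]
where $c(d,\rho)$ depends only on $d$ and $\rho$.
\end{proposition}

\subsection{Initial forms}

Let $\cH_i=H_{i+1}\otimes\cdots\otimes H_m$, a vector space over $F_i$. For $v\in\cH_i$, write $\mult_jv$ for the multiplicity at $(j\sigma_{i+1},\ldots,j\sigma_m)$.

A nonzero $v\in\cH_{i-1}$ is a Laurent series $\sum v_\nu u^\nu$ with coefficients in $\cH_i\otimes F_{i-1}$. For $j\in I$, scale $v(q_i^ju)$ to have Gauss norm one, and let $\init_j(v)\in\cH_i[u^{\pm1}]$ be its reduction. Let $\lead_j(v)\in\cH_i$ be the coefficient of the highest power of $u$ in $\init_j(v)$, and let $s_j(v)$ be the difference between the highest and lowest exponents.

\begin{lemma}\label{Lem:Initial}
Only exponents $-d<\nu\le d$ occur in $\init_j(v)$. Moreover,
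\[
\sum_{j\in I}s_j(v)\le 2d\qquad\text{and}\qquad \mult_jv\le s_j(v)+\mult_j\lead_j(v).
\]
\end{lemma}

\begin{proof}
Since $v_{\nu+d}=q_i^{M\nu}v_\nu$, the valuation of the term of $v(q_i^ju)$ with exponent $\nu+d$ exceeds that of the term with exponent $\nu$ by $M\nu+dj$. This is positive for $\nu\ge1$ and negative for $\nu\le-d$, which proves the first claim. Each exponent in $\init_{j+1}(v)$ is at most each exponent in $\init_j(v)$, which proves the first inequality.

The vanishing of Taylor coefficients is preserved by reduction. So $\init_j(v)$ has multiplicity at least $\mult_jv$ at $(1,j\sigma_{i+1},\ldots,j\sigma_m)$. Up to a power of $u$, it is a polynomial in $u-1$ of degree $s_j(v)$ with leading coefficient $\lead_j(v)$. The second inequality follows.
\end{proof}

For a subspace $U\subset\cH_{i-1}$, the initial forms of its elements, together with zero, form a subspace $\init_j(U)$ of the same dimension. Let $U_\nu\subset\cH_i$ consist of the coefficients of $u^\nu$ in the elements of $\init_j(U)$ of degree at most $\nu$. Then $\sum_\nu\dim U_\nu=\dim U$. Let $\lead_j(U)$ be the list of the nonzero $U_\nu$.

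By Lemma~\ref{Lem:Initial}, we may compute $\init_j(U)$ after discarding the exponents outside $(-d,d]$. Substituting $q_i^ju$ for $u$ multiplies a Pl\"ucker coordinate of $U$ of total exponent $e$ by $q_i^{je}$. The least valuation of a Pl\"ucker coordinate is therefore a concave piecewise linear function of the real variable $j$, with at most $2d\dim U$ corners. Call these the \emph{breaks} of $U$. Strictly between consecutive breaks, $\init_j(U)$ is independent of $j$ and its Pl\"ucker vector is homogeneous, so $\init_j(U)=\bigoplus u^\nu U_\nu$.

\subsection{Arrangements}

An \emph{arrangement} $\cA$ is a finite list of nonzero subspaces whose dimensions add up to at most $\rho$. Its \emph{excess} is $\sum_{U\in\cA}(\dim U-1)$. We write $\cA\prec\cA'$ if every member of $\cA$ lies in a member of $\cA'$. Applying $\lead_j$ to all members takes arrangements in $\cH_{i-1}$ to arrangements in $\cH_i$. It preserves $\prec$ and does not increase the excess.

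The breaks of the members of $\cA$ divide any interval in $I$ into at most
\[
\gamma=4d\rho+1
\]
\emph{cells}, of three kinds. A \emph{tied} cell is a single integer that is a break. The other cells are the maximal intervals not containing or crossing a break. Such a cell is \emph{pure} if each member of $\cA$ has only one nonzero $U_\nu$ on it, and \emph{split} otherwise.

\begin{lemma}\label{Lem:Cells}
On a split cell, $\lead_j(\cA)$ is constant and has smaller excess than $\cA$. If $\cA'\prec\cA$, then any interval contained in a pure cell for $\cA$ is a single pure cell for $\cA'$.
\end{lemma}

\begin{proof}
On a split cell, the total dimension is unchanged and the number of members increases. For the second statement, let $U'\subset U$, and suppose $\init_j(U)\subset u^\nu\cH_i$ throughout the interval, with $\nu$ fixed. The same then holds for $U'$. So the only dominant total exponent for $U'$ at each end of the interval is $\nu\dim U'$. By concavity there is no break in between.
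\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Zeros}]
Put $f_{0,j}=f$ and $f_{i,j}=\lead_j(f_{i-1,j})\in\cH_i$. Each $f_{m,j}$ is a nonzero constant, so Lemma~\ref{Lem:Initial} gives
\begin{equation}\label{Eq:Spread}
\sum_j\mult_jf\le\sum_{i=1}^m\sum_js_j(f_{i-1,j}).
\end{equation}

The contractions of $f$ with linear forms on $H_1\otimes\cdots\otimes H_i$ span a subspace $S_i^0\subset\cH_i\otimes F_0$ of dimension at most $\rho$, and $S_{i-1}^0\subset H_i\otimes S_i^0$. Let $S_i\subset\cH_i$ be the result of reducing $S_i^0$ successively to $F_1,\ldots,F_i$. The inclusion survives the first $i-1$ reductions, so $\lead_j(S_{i-1})\prec\{S_i\}$.

At each stage $i$ we construct the following data, for \emph{levels} $0\le\ell\le\rho-1$.
\begin{itemize}
\item Sets of cuts $B_0\supset\cdots\supset B_{\rho-1}=\emptyset$, where a cut is a gap between consecutive elements of $I$. The set $B_\ell$ divides $I$ into \emph{blocks} of level $\ell$.
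\item Arrangements $\cA_\ell(j)$ in $\cH_i$ of excess at most $\ell$, constant on the blocks of level $\ell$, with
\[
\{\langle f_{i,j}\rangle\}\prec\cA_0(j)\prec\cdots\prec\cA_{\rho-1}(j)=\{S_i\}.
\]
\end{itemize}
At stage $0$ there are no cuts, and all arrangements equal $\{\langle f\rangle\}$.

Given the data at stage $i-1$, divide each block into cells using its own arrangement. Call a block \emph{active} unless it is a single pure cell, and let $x_\ell$ be the number of active blocks of level $\ell$. Let $T_\ell$ be the set of cuts separating cells within blocks of level $\ell$, so $|T_\ell|\le\gamma x_\ell$. For $\ell<\rho-1$, let $\Delta_\ell$ be the set of cuts in $B_\ell$ interior to a split cell of level $\ell+1$. Define
\[
B'_\ell=(B_\ell\smallsetminus\Delta_\ell)\cup T_{\ell+1}\cup\cdots\cup T_{\rho-1}
\]
and
\[
\cA'_\ell(j)=\begin{cases}\lead_j\cA_{\ell+1}(j)&\text{if $j$ lies in a split cell of level $\ell+1$,}\\ \lead_j\cA_\ell(j)&\text{otherwise.}\end{cases}
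\]
At the top level take $\{S_i\}$ and no cuts.

These are valid data at stage $i$. The sets $B'_\ell$ are nested, because $\Delta_\ell$ is disjoint from $B_{\ell+1}$. The arrangements are nested, because
\[
\lead_j\cA_\ell(j)\prec\cA'_\ell(j)\prec\lead_j\cA_{\ell+1}(j).
\]
Each new block of level $\ell$ lies in one cell of level $\ell+1$. If that cell is not split, the block also lies in one old block of level $\ell$. Lemma~\ref{Lem:Cells} now shows that $\cA'_\ell$ is constant on the block and has excess at most $\ell$.

By Lemma~\ref{Lem:Cells}, an active block of level $\ell<\rho-1$ is not contained in a pure cell of level $\ell+1$. So either it has a cut of $T_{\ell+1}$ in its interior, or it lies in a split or tied cell of level $\ell+1$. There are at most $\gamma x_{\ell+1}$ such cells. The number of blocks contained in one of them is at most one more than the number of cuts of $\Delta_\ell$ inside it. Hence
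\[
x_\ell\le|\Delta_\ell|+2\gamma x_{\ell+1}.
\]
Let $N_\ell$ be the sum of $x_\ell$ over all $m$ steps. Every cut deleted from $B_\ell$ was inserted earlier, as an element of some $T_e$ with $e>\ell$. It follows that $N_\ell\le3\gamma\sum_{e>\ell}N_e$. Since $N_{\rho-1}\le m$, we obtain $N_0\le(3\gamma+1)^{\rho-1}m$.

On a block of level zero, each $f_{i-1,j}$ lies on one of at most $\rho$ fixed lines. The block contributes at most $2d\rho$ to \eqref{Eq:Spread}, by Lemma~\ref{Lem:Initial}, and it contributes nothing unless it is active. Thus $c(d,\rho)=2d\rho(3\gamma+1)^{\rho-1}$ works.
\end{proof}

\section{A tower of degenerations}\label{Sec:Tower}

When $k=\infty$, replace $k$ by $ng+1$. By Section~\ref{Sec:Facts}(2), this does not change $\beta_k(a,b)$ for any nonempty locus. Put $M=gk$. The point $\tau_i=g\sigma_i\in Y_i$ has order $k$.

We construct a curve $X_m$ of genus $g-m$ over an algebraically closed field $K_m$, with marked points $P_m$ and $Q$. Start with $K_g=F_0$ and $X_g=\PP^1$. Given $X_m$, attach $Y_m$ by gluing its origin to $P_m$. Smooth this curve over $K_m[\![t]\!]$ with regular total space, and let $P_{m-1}$ and $Q$ be sections through $\tau_m$ and $Q$. Let $K_{m-1}$ be the algebraic closure of $K_m(\!(t)\!)$, and let $X_{m-1}$ be the geometric generic fiber.

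In the case of covers of degree $k$, we also require that $kP_m\sim kQ$ for all $m$. This can be arranged inductively, as in \cite{Lar}. The functions with divisors $k(P_m-Q)$ on $X_m$ and $k(\tau_m)-k(0)$ on $Y_m$ define a tame admissible cover, which has a smoothing of the required kind \cite{HM}. In particular, $X_0$ is then a cover of $\PP^1$ of degree $k$.

Write $J_m=\Jac(X_m)$. The line bundles of multidegree zero on each smoothing form an abelian scheme with generic fiber $J_{m-1}$ and special fiber $Y_m\times J_m$. Reducing repeatedly gives a homomorphism
\[
\red\colon J_m(K_m)\to (Y_{m+1}\times\cdots\times Y_g)(F_0),
\]
which is surjective by Hensel's lemma. Write $\sigma=(\sigma_{m+1},\ldots,\sigma_g)$. The multidegree zero extension of $\cO(P_{m-1}-Q)$ is $\cO(P_{m-1}-Q+Y_m)$, whose special fiber is $(\tau_m,\cO(P_m-Q))$. Hence $\red\cO(P_m-Q)=g\sigma$.

Theorem~\ref{Thm:Main} will follow from the next inequality.

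\begin{theorem}\label{Thm:Sum}
For each $n$ there is a constant $C_n\ge1$ with the following property. Let $E$ be a semistable bundle of rank at most $n$ on one of the curves $X_m$, with $\chi(E)\le0$. Let $I'\subset I$, and for each $j\in I'$ let $\xi_j\in J_m$ satisfy $\red\xi_j=j\sigma$. Then
\[
\sum_{j\in I'}h^0(E\otimes\xi_j)\le C_n(g+|I'|).
\]
\end{theorem}

\section{A special case: line bundles}

This section is only an illustration. Let $E$ be a line bundle on $X_0$ with $\chi(E)=0$. The theta divisor $W^1(E)$ has multiplicity at least $h^0(E\otimes\xi)$ at each point $\xi$. Its reduction to $Y_1\times\cdots\times Y_g$ is the sum of the preimages of points $y_i\in Y_i$. For each $i$, at most one $j\in I$ has $j\sigma_i=y_i$. So $\sum h^0(E\otimes\xi_j)\le g$. This is the case of width one.

\section{Degenerations of bounded width}

Fix $n$ and an integer $\chi_0$ with $-n<\chi_0\le0$. Choose disjoint reduced divisors $D$ and $D'$ of degree $g+5n^2$ on $X_g$, avoiding the marked points, and lift them successively to every $X_m$. Put $r=\chi_0+n\deg D$. Let $A_m=Y_1\times\cdots\times Y_m$, and write $t_\alpha$ for translation by $\alpha$.

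\subsection{Narrow families}

\begin{definition}
A \emph{narrow family} on $X_m$ is a bundle $E_m$ of rank $n$, together with a subsheaf $W$ of its base change to the function field $K_m(A_m)$, such that
\begin{enumerate}
\item[(N1)] $W\supset E_m(-(n-1)P_m)$ and $\chi(W)=\chi_0$;
\item[(N2)] every subsheaf of $E_m$ has Euler characteristic at most $3n^2$;
\item[(N3)] the points $\alpha\in A_m(F_0)$ with $W(-P_m)\subset t_\alpha^*W$ generate $A_m(F_0)$.
\end{enumerate}
\end{definition}

By (N1), $\chi_0\le\chi(E_m)\le\chi_0+n^2$. For every $\xi$ of degree zero,
\[
H^0(E_m(-D')\otimes\xi)=0\qquad\text{and}\qquad H^1(E_m(D-nP_m)\otimes\xi)=0.
\]
Indeed, a nonzero element of the first group gives a subsheaf of $E_m$ with $\chi=5n^2+1$. A nonzero element of the dual of the second gives a quotient with $\chi\le n-1-5n^2$, whose kernel violates (N2).

Let $\cP$ be the Poincar\'e bundle on $X_m\times J_m$, rigidified along $Q$. Let $\cV^-\subset\cV$ be the vector bundles on $J_m$ obtained by pushing forward $E_m(D-nP_m)\otimes\cP$ and $E_m(D)\otimes\cP$. Evaluation makes $\cV$ a subbundle of
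\[
\cU=\cU_D\oplus\cU_{D'}=\bigoplus_{x\in D+D'}(E_m(D)\otimes\cP)|_{\{x\}\times J_m}.
\]
Over the generic point of $A_m\times J_m$, the space $H^0(W(D)\otimes\cP)$ is an $r$-dimensional subspace of $\cV$.

\begin{definition}
A \emph{Pl\"ucker section} of a narrow family is a nonzero section
\[
\Phi\in H^0\big(A_m\times J_m,\ L_1\boxtimes\cdots\boxtimes L_m\boxtimes(\cL\otimes\Lambda^r\cU)\big)
\]
whose generic value spans $\Lambda^rH^0(W(D)\otimes\cP)$. Here each $L_i$ is a line bundle of degree $n$ on $Y_i$, and $\cL$ is algebraically equivalent to $n\Theta$.
\end{definition}

\begin{lemma}\label{Lem:Factor}
Every Pl\"ucker section has the form $\Phi=\iota(f)$. Here $S$ is a vector space of dimension at most $2^{n^2}$, the map $\iota\colon S\otimes\cO_{J_m}\to\cL\otimes\Lambda^r\cV$ is the inclusion of a subbundle, and $f\in H^0(A_m,L_1\boxtimes\cdots\boxtimes L_m)\otimes S$.
\end{lemma}

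\begin{proof}
Let $Z=E_m/E_m(-nP_m)$, of dimension $n^2$. Let $W_0\subset Z\otimes K_m(A_m)$ be the image of $W$, and let $w$ be its dimension. Take $S\subset\Lambda^wZ$ to be the smallest subspace whose base change contains $\Lambda^wW_0$. Since $W_0$ is a submodule, a unit $h$ on the scheme $nP_m$ acts on $\Lambda^wW_0$ by the scalar $h(P_m)^w$. It therefore acts on $S$ by the same scalar.

Local trivializations of $\cP$ along $nP_m\times J_m$ identify $\cV/\cV^-$ with the trivial bundle with fiber $Z$, and the transition functions are such units. So $S\otimes\cP_{P_m}^w$ is a subbundle of $\Lambda^w(\cV/\cV^-)$. Tensoring with $\det\cV^-$, we get a subbundle
\[
S\otimes\cL_0^{-1}\subset\Lambda^r\cV,\qquad\text{where }\cL_0^{-1}=\det\cV^-\otimes\cP_{P_m}^w.
\]
Filtering $E_m$ by line bundles shows that $\cL_0$ is algebraically equivalent to $n\Theta$. The section $\Phi$ takes values in this subbundle at the generic point, hence everywhere. So the algebraically trivial bundle $\cL\otimes\cL_0^{-1}$ has a nonzero section, and is trivial.
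\end{proof}

The next lemma keeps the families narrow as elliptic curves are split off.

\begin{lemma}\label{Lem:Narrow}
Let $\kappa\supset F_0$ be algebraically closed, let $H$ be a free $\kappa[\![z]\!]$-module of rank $n$, and let $W$ be a lattice in its base change to $\kappa(A_m)[\![z]\!]$. Suppose that $W$ lies in no proper sublattice of $H$ defined over $\kappa$, and that the points $\alpha$ with $zW\subset t_\alpha^*W$ generate $A_m(F_0)$. Then $W\supset z^{n-1}H$.
\end{lemma}

\begin{proof}
Let $G_i$ be the image of $z^{-i}W\cap H$ in $(H/zH)\otimes\kappa(A_m)$. Then $G_i\subset G_{i+1}$, and $G_i\subset t_\alpha^*G_{i+1}$ for each of the given points $\alpha$. If $G_i=G_{i+1}$, then $G_i$ is invariant under the Zariski dense group $A_m(F_0)$, and so is defined over $\kappa$. It contains $G_0$, so by the first hypothesis it is the whole space. Thus the dimensions increase strictly until they reach $n$. Since $G_0\ne0$, the space $G_{n-1}$ has dimension $n$. Nakayama's lemma finishes the proof.
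\end{proof}

\subsection{Splitting off one elliptic curve}

\begin{proposition}\label{Prop:Step}
Let $m<g$, and let $(E_m,W)$ be a narrow family on $X_m$ with Pl\"ucker section $\Phi$. Suppose $E_m$ is semistable. Then there is a narrow family $(E_{m+1},W')$ on $X_{m+1}$ with a Pl\"ucker section $\Phi'$ that is the reduction of $\Phi$, with respect to suitable models of the $L_i$, $\cL$, $\cU_D$ and $\cU_{D'}$.
\end{proposition}

\begin{proof}
Write $\kappa=K_{m+1}$, $X'=X_{m+1}$, $Y=Y_{m+1}$, $P=P_m$ and $P'=P_{m+1}$. We work over the valuation ring $R$ of a large finite extension of $\kappa(\!(t)\!)$. Let $\cX$ be the base change to $R$ of the chosen model of $X_m$, and let $\cJ$ be its relative Jacobian.

Contract $Y$ to a point $o$ \cite[\S6.7]{BLR}. This gives a normal projective model $\cX^c$, whose special fiber is an integral curve with normalization $X'$. Put $\cX^\circ=\cX^c\smallsetminus\{o\}=\cX\smallsetminus Y$. By Section~\ref{Sec:Facts}(1), $E_m$ has a flat extension $\cE$ to $\cX^c$ with semistable special fiber $\overline\cE$. It is locally free on $\cX^\circ$.

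Let $O$ be the local ring of $A_m\times\cJ$ at the generic point of its special fiber. It is a discrete valuation ring with residue field $\kappa(A_{m+1}\times J_{m+1})$. A vector bundle $\cG$ on $\cX^\circ_O$ has a unique reflexive extension to $\cX^c_O$. Write $\overline\cG$ for the special fiber of this extension. It is torsion free, and has the same Euler characteristic as the generic fiber. A map of bundles that is an isomorphism at the generic point of $X'$ induces an injection on these special fibers.

Let $\cW\subset\cE$ be the bundle on $\cX^\circ_O$ that equals $W$ on the generic fiber and equals $\cE$ away from $P$. From now on, $\cG=\cW\otimes\cP$. Away from $o$, the sheaf $\overline\cG$ is $\overline\cE\otimes\cP'$, where $\cP'$ is the Poincar\'e bundle of $X'$.

Translation by $(\alpha,\lambda)\in A_m(F_0)\times\cJ(R)$ induces an automorphism of $O$. Pullback by it commutes with passage to the special fiber, and carries $\cG$ to $t_\alpha^*\cW\otimes\cP\otimes\lambda$. The first two steps use this symmetry.

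\medskip
\emph{Step 1: construction of $W'$.} Let $B$ be a divisor of degree zero on $X'\smallsetminus\{P'\}$. Lift it to a combination of sections of $\cX^\circ$, and let $\lambda$ be the associated line bundle. Then $\cG\otimes\lambda$ coincides with $\cG$ near $o$. Hence an isomorphism $t_B^*\cP'\cong\cP'(B)$ on $X'$ identifies the stalks of $t_B^*\overline\cG$ and $\overline\cG$ at $o$.

Take $B$ to be the divisor of a function $h\in\kappa(X')$ that is a unit at $P'$. Then $t_B$ is the identity, and the isomorphism is a scalar multiple of $h^{-1}$. So $\overline\cG_o$ is stable under all such $h$, and hence under a local parameter at $P'$. It is also stable under the constants and under a power of the maximal ideal of $P'$, since these lie in the local ring at $o$. It is therefore a module over the local ring of $P'$.

Thus $\overline\cG$ is the pushforward of $W'\otimes\cP'$, for a vector bundle $W'$ on $X'$ that agrees with $\overline\cE$ away from $P'$. We have $\chi(W')=\chi_0$. For arbitrary $B$, the identification above says that $t_B^*W'=W'$. These translations exhaust $J_{m+1}(\kappa)$, so $W'$ is defined over $\kappa(A_{m+1})$.

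\medskip
\emph{Step 2: conditions (N3) and (N1).} Let $y\in Y(F_0)$ be nonzero, let $\tilde y$ be a section through $y$, and let $\lambda$ be the multidegree zero extension of $\cO(\tilde y-Q)$. It equals $\cO(\tilde y-Q)$ on $\cX^\circ$, and its special fiber is $(y,\cO(P'-Q))$. The inclusion $\cG(-Q)\subset\cG\otimes\lambda$ reduces to
\[
W'\otimes\cP'(-Q)\subset t_{(0,y)}^*W'\otimes\cP'(P'-Q).
\]
That is, $W'(-P')\subset t_{(0,y)}^*W'$.

Next take $\tilde y=P$, and suppose $W(-P)\subset t_\alpha^*W$. Then $\cG(-Q)\subset t_\alpha^*\cW\otimes\cP\otimes\lambda$, and the same computation gives $W'(-P')\subset t_{(\alpha,\tau_{m+1})}^*W'$. The points $(0,y)$ and $(\alpha,\tau_{m+1})$ generate $A_{m+1}(F_0)$, which proves (N3).

Among the bundles on $X'$ that are defined over $\kappa$, agree with $\overline\cE$ away from $P'$, and contain $W'$ after base change, let $E_{m+1}$ be the smallest. Lemma~\ref{Lem:Narrow} gives (N1).

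\medskip
\emph{Step 3: condition (N2).} Let $\cN\subset\overline\cE$ be the special fiber of the reflexive extension of $\cE(-nP)$. Then $\chi(\cN)\ge\chi_0-n^2$.

Let $g'$ be the genus of $X'$. The line bundle $\cP(P+g'Q)$ on $\cX_O$ restricts to a generic line bundle of degree one on $Y$, and of degree $g'$ on $X'$. Each restriction has vanishing $H^1$ and a section that is nonzero at the node. So $\cP(P+g'Q)$ has a section $s$ that is nonzero at the node. By (N1), multiplication by $s$ maps $\cE(-nP-g'Q)$ into $\cG$. Since $s$ generates $\cP'$ at $P'$, passing to special fibers shows that $\cN\subset W'$.

Hence $\cN\subset E_{m+1}$, with colength at most $2n^2$. For any subsheaf $G\subset E_{m+1}$, semistability of $\overline\cE$ gives
\[
\chi(G)\le\chi(G\cap\cN)+2n^2\le\max\{0,\chi(E_m)\}+2n^2\le3n^2.
\]

\medskip
\emph{Step 4: the Pl\"ucker section.} Extend the $L_i$ over $R$, and extend $\cL$ to $\cJ$. The principal polarization specializes to the product polarization. So the special fiber of $\cL$ is $L_{m+1}\boxtimes\cL'$, with $\deg L_{m+1}=n$ and $\cL'$ algebraically equivalent to $n\Theta$. Extend $\cU_D$ and $\cU_{D'}$ using $\cE$ and $\cP$. Their special fibers are the corresponding bundles for $E_{m+1}$. Let $\Phi'$ be the reduction of $\Phi$.

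The sections of $\cG(D)$ form a free $O$-module of rank $r$. Its reduction injects into $H^0(W'(D)\otimes\cP')$, which has dimension $r$ and injects into the special fiber of $\cU$. So this module is saturated in $\cU\otimes O$, and the generic value of $\Phi'$ spans $\Lambda^rH^0(W'(D)\otimes\cP')$.
\end{proof}

\section{Proof of Theorem~\ref{Thm:Main}}

\begin{proof}[Proof of Theorem~\ref{Thm:Sum}]
We use induction on the rank $n$. To simplify notation, suppose that $E$ lives on $X_0$; the argument is identical for the other curves in the tower. Twisting by a nonnegative multiple of $Q$, we may assume that $\chi_0=\chi(E)$ satisfies $-n<\chi_0\le0$.

Then $E_0=W=E$ is a narrow family, and the determinant of $\cV\subset\cU$ is a Pl\"ucker section $\Phi_0$. Apply Proposition~\ref{Prop:Step} until we reach an index $m$ such that $m=g$ or $E_m$ is not semistable. Write $\Phi_m=\iota(f)$ as in Lemma~\ref{Lem:Factor}. Let $(\alpha_j,\xi'_j)\in A_m\times J_m$ be the reduction of $\xi_j$. We claim that
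\begin{equation}\label{Eq:Compare}
h^0(E\otimes\xi_j)\le\mult_{\alpha_j}f+h^0(E_m\otimes\xi'_j).
\end{equation}

Write $\Phi_i^{(e)}$ for the component of $\Phi_i$ in $\Lambda^{r-e}\cU_D\otimes\Lambda^e\cU_{D'}$, and put $h=h^0(E\otimes\xi_j)$. On $J_0$, the map $\cV\to\cU_D$ has kernel of dimension $h$ at $\xi_j$. So each coordinate of $\Phi_0^{(e)}$ is the determinant of a matrix of corank at least $h-e$ at $\xi_j$, and it vanishes there to order at least $h-e$. Reducing, we find
\[
\mult_{(\alpha_j,\xi'_j)}\Phi_m^{(e)}\ge h-e\qquad\text{for all }e.
\]

Choose a formal arc in $A_m\times\{\xi'_j\}$ through $(\alpha_j,\xi'_j)$ along which $f$ has order exactly $\mult_{\alpha_j}f$. Since $\iota$ is injective on fibers, $\Phi_m$ has the same order. Its leading coefficient is decomposable, so it is the Pl\"ucker vector of an $r$-dimensional subspace $V\subset H^0(E_m(D)\otimes\xi'_j)$. Let $e$ be the dimension of the kernel of $V\to\cU_D$. Then $e\le h^0(E_m\otimes\xi'_j)$, and the component of the Pl\"ucker vector with index $e$ is nonzero. Therefore $h-e\le\mult_{\alpha_j}f$, which proves \eqref{Eq:Compare}.

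By Lemma~\ref{Lem:Factor}, the tensor $\Phi_i$ has rank at most $2^{n^2}$ across the division between $A_i$ and $J_i$. This bound persists under all later reductions. So any nonzero coordinate of $f$ with respect to a basis of $S$ has width at most $2^{n^2}$. Reduce such a coordinate from $K_m$ down to $F_0$. The point $\alpha_j$ reduces to $(j\sigma_1,\ldots,j\sigma_m)$. A line bundle of degree $n$ on $Y_i$ embeds in any line bundle of degree $n+1$, so Proposition~\ref{Prop:Zeros} applies with $d=n+1$. It gives
\[
\sum_{j\in I'}\mult_{\alpha_j}f\le c(n+1,2^{n^2})\,g.
\]

It remains to bound the last term of \eqref{Eq:Compare}. If $m=g$, then $E_m$ is a bundle on $\PP^1$, and (N2) gives $h^0(E_m)\le3n^2$. Otherwise the Harder-Narasimhan quotients $G$ of $E_m$ have rank less than $n$. By (N2) they satisfy $\chi(G(-3n^2Q))\le0$. Since
\[
h^0(E_m\otimes\xi'_j)\le3n^3+\sum_Gh^0(G(-3n^2Q)\otimes\xi'_j),
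\]
the inductive hypothesis on $X_m$ applies. We may take $C_0=0$ and
\[
C_n=c(n+1,2^{n^2})+nC_{n-1}+3n^3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Put $c_n=100nC_n$. For fixed $n$ and $g$, only finitely many pairs $(a,b)$ give nonempty loci, and the semistable bundles involved form a bounded family. The conclusion is therefore a constructible condition on $X$, and it suffices to prove it for the geometric generic curve of $M_g$ or of the locus of degree $k$ covers.

We may then take $X$ to be the geometric generic fiber of a smooth family over a complete discrete valuation ring, with special fiber $X_0$. Its Jacobian is simple, by Section~\ref{Sec:Facts}(4). Choose $\eta\in J_0$ with $\red\eta=\sigma$, and lift it to $\Jac(X)$.

Let $Z$ be a component of $W^a(E)$, of codimension $c$. Put $N=\max\{1,\lfloor g/(c+1)\rfloor\}$, so that
\[
N\le g,\qquad Nc\le g,\qquad g\le2N(c+1).
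\]
By repeated use of Section~\ref{Sec:Facts}(3), the translates $Z\otimes\eta^{-l}$, for $0\le l<N$, have a common point $\xi$. Let $E_0$ be a semistable limit of $E\otimes\xi$ on $X_0$. Then $h^0(E_0\otimes\eta^l)\ge a$ for $0\le l<N$.

Put $s=\lfloor(b-a)/n\rfloor$, so $\chi(E_0(sQ))\le0$. For $0\le j\le s+\lfloor a/2n\rfloor$, we have
\[
h^0\big(E_0(sQ)\otimes\cO(jP_0-jQ)\otimes\eta^l\big)\ge a-n\max\{0,j-s\}\ge a/2.
\]
The number of such $j$ exceeds both $(b-a)/n$ and $a/2n$, so it is at least $b/3n$. The number $t$ of them with $j<k$ is therefore at least $\min\{b,k\}/3n$.

The line bundle $\cO(jP_0-jQ)\otimes\eta^l$ reduces to $(jg+l)\sigma$. For $j<k$ and $l<N$, the integers $jg+l$ are distinct elements of $I$. Theorem~\ref{Thm:Sum} gives
\[
Nta/2\le C_n(g+Nt).
\]
Since $a\ge4C_n$, it follows that $Nta\le4C_ng\le8C_nN(c+1)$. Thus
\[
a\min\{b,k\}\le24nC_n(c+1).
\]
As $a\ge c_n$, this forces $c\ge1$. Hence $a\min\{b,k\}\le48nC_nc$.

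The conclusion $c\ge1$ applies equally to $E(sQ)$, so $W^a(E(sQ))$ is a proper subset of $\Jac(X)$. It contains the sum of $Z$ and $s$ copies of the Abel-Jacobi curve based at $Q$. This curve generates the Jacobian, so adding it to a proper irreducible closed subvariety raises the dimension. Therefore $c\ge s+1$, and $b<a+nc\le49nC_nc$. Altogether, $\beta_k(a,b)\le c_nc$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Moduli}]
First suppose $a\ge c_n$. Let $B$ be a component of the locus in (1), and let $E\in B$. The moduli space of stable bundles is smooth. So the preimage of $B$ under $\xi\mapsto E\otimes\xi$ has codimension at most that of $B$. This preimage lies in $W^a(E)$, and Theorem~\ref{Thm:Main} gives (1). Part (2) holds because a nonempty subset of $\Jac(X)$ has codimension at most $g$.

Now suppose $a<c_n$, so $\beta_k(a,b)\le2c_nb$. Part (2) follows from $b\le ng$. For (1), let $s$ be a nonzero section of a stable bundle $E$. Evaluation at $s$ is a generically surjective map $\mathcal{E}nd(E)\to E$, so it is surjective on $H^1$. The space of pairs $(E,[s])$ is therefore smooth, and its dimension is that of the moduli space plus $\chi(E)-1$. Hence $B$ has codimension at least $b-a+1\ge b/a\ge b/c_n$.
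\end{proof}

\begin{thebibliography}{CDPR12}

\bibitem[BaF18]{BaF} B.~Bakker and G.~Farkas. The Mercat conjecture for stable rank 2 vector bundles on general curves. \emph{Amer. J. Math.} 140, 2018.

\bibitem[BeF98]{BeF} A.~Bertram and B.~Feinberg. On stable rank two bundles with canonical determinant and many sections. In \emph{Algebraic geometry}, Lecture Notes in Pure and Appl. Math. 200. Dekker, 1998.

\bibitem[BLR90]{BLR} S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud. \emph{N\'eron models}. Springer, 1990.

\bibitem[BGN97]{BGN} L.~Brambila-Paz, I.~Grzegorczyk, and P.~Newstead. Geography of Brill-Noether loci for small slopes. \emph{J. Algebraic Geom.} 6, 1997.

\bibitem[CDPR12]{CDPR} F.~Cools, J.~Draisma, S.~Payne, and E.~Robeva. A tropical proof of the Brill-Noether theorem. \emph{Adv. Math.} 230, 2012.

\bibitem[DM25]{DM} O.~Debarre and B.~Moonen. B\'ezout's theorem for abelian varieties. arXiv:2509.14940.

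\bibitem[FL18]{FL} S.~Feyzbakhsh and C.~Li. Higher rank Clifford indices of curves on a K3 surface. arXiv:1810.10825.

\bibitem[Ful69]{Ful} W.~Fulton. Hurwitz schemes and irreducibility of moduli of algebraic curves. \emph{Ann. of Math.} 90, 1969.

\bibitem[GH80]{GH} P.~Griffiths and J.~Harris. On the variety of special linear systems on a general algebraic curve. \emph{Duke Math. J.} 47, 1980.

\bibitem[HM82]{HM} J.~Harris and D.~Mumford. On the Kodaira dimension of the moduli space of curves. \emph{Invent. Math.} 67, 1982.

\bibitem[JP14]{JP} D.~Jensen and S.~Payne. Tropical independence I: Shapes of divisors and a proof of the Gieseker-Petri theorem. \emph{Algebra Number Theory} 8, 2014.

\bibitem[JR21]{JR} D.~Jensen and D.~Ranganathan. Brill-Noether theory for curves of a fixed gonality. \emph{Forum Math. Pi} 9, 2021.

\bibitem[Koi76]{Koi} S.~Koizumi. The ring of algebraic correspondences on a generic curve of genus $g$. \emph{Nagoya Math. J.} 60, 1976.

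\bibitem[Lan04]{Langer} A.~Langer. Moduli spaces of sheaves in mixed characteristic. \emph{Duke Math. J.} 124, 2004.

\bibitem[Lan75]{Langton} S.~Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.} 101, 1975.

\bibitem[Lar21]{Lar} H.~Larson. A refined Brill-Noether theory over Hurwitz spaces. \emph{Invent. Math.} 224, 2021.

\bibitem[Mor76]{Mor} S.~Mori. The endomorphism rings of some abelian varieties. \emph{Japan. J. Math.} 2, 1976.

\bibitem[Muk95]{Muk} S.~Mukai. Vector bundles and Brill-Noether theory. In \emph{Current topics in complex algebraic geometry}, MSRI Publ. 28, 1995.

\bibitem[New21]{New} P.~Newstead. Higher rank Brill-Noether theory and coherent systems: open questions. arXiv:2108.08169.

\bibitem[Nis91]{Nis} N.~Nisan. Lower bounds for non-commutative computation. In \emph{Proc. 23rd ACM Symposium on Theory of Computing}, 1991.

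\bibitem[Pfl17]{Pfl} N.~Pflueger. Brill-Noether varieties of $k$-gonal curves. \emph{Adv. Math.} 312, 2017.

\bibitem[Ray82]{Ray} M.~Raynaud. Sections des fibr\'es vectoriels sur une courbe. \emph{Bull. Soc. Math. France} 110, 1982.

\bibitem[Seg89]{Seg} G.~Segal. Loop groups and harmonic maps. In \emph{Advances in homotopy theory}, London Math. Soc. Lecture Note Ser. 139, 1989.

\bibitem[Tei91]{Tei91} M.~Teixidor i Bigas. Brill-Noether theory for stable vector bundles. \emph{Duke Math. J.} 62, 1991.

\bibitem[Tei14]{Tei14} M.~Teixidor i Bigas. Injectivity of the Petri map for twisted Brill-Noether loci. \emph{Manuscripta Math.} 145, 2014.

\bibitem[Uhl89]{Uhl} K.~Uhlenbeck. Harmonic maps into Lie groups (classical solutions of the chiral model). \emph{J. Differential Geom.} 30, 1989.

\end{thebibliography}

\end{document}
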